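# Santa Claus below the logarithmic barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a quasi-polynomial-time $O((\log\log n)^3)$-approximation for the general max-min allocation (Santa Claus) problem. It applies to arbitrary monotone submodular valuations given by value oracles. The best previous guarantee, even for additive valuations, was the polylogarithmic ratio of Chakrabarty, Chuzhoy and Khanna (2009). The same proof gives a polynomial-time constant-factor approximation for the restricted submodular case.

## 1. Introduction

In max-min allocation, each player $i$ has a monotone valuation $f_i$ on sets of indivisible items, with $f_i(\emptyset)=0$. We seek disjoint sets $S_i$ maximizing $\min_i f_i(S_i)$. Let $n$ be the number of players plus the number of items. We assume that $n$ is large, and logarithms have base two.

**Previous results.** The restricted additive case, in which item $j$ is worth either $v_j$ or $0$ to each player, has constant-factor approximations. Asadpour, Feige and Saberi [2] bounded the integrality gap of the configuration LP by 4. Poláček and Svensson [18] obtained ratio $4+\varepsilon$ in quasi-polynomial time, and polynomial time was reached in [13, 14]. The gap is now known to be at most 3.4 [9].

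Much less is known about the general problem.

- With $k$ players, the configuration LP has gap $\Theta(\sqrt k)$ [6, 12].
- For additive valuations, Chakrabarty, Chuzhoy and Khanna [10] obtained ratio $n^\varepsilon\operatorname{polylog} n$ in time $n^{O(1/\varepsilon)}$. This gives a polylogarithmic ratio in quasi-polynomial time. Bamas, Morell and Rohwedder [4] extended these guarantees to submodular valuations.
- The best known hardness factor is 2 [8].

Bamas and Rohwedder [5] identify the existence of a sublogarithmic approximation as one of the two most pressing questions about the problem. They obtain ratio $O((\log\log n)^{20})$ in quasi-polynomial time for a special case, max-min degree arborescence, and leave the general case open. We answer the question in general.

**Theorem 1.** There is an absolute constant $c$ such that, for $c(\log\log n)^3\le\alpha\le n$, max-min allocation with monotone submodular valuations has a randomized $\alpha$-approximation that uses value queries and runs in expected time $n^{O(\log n/\log\alpha)}$.

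In particular, the problem has no $\log^{\varepsilon}n$ hardness of approximation, for any $\varepsilon>0$, unless NP has randomized quasi-polynomial-time algorithms.

In the *restricted submodular case*, $f_i(S)=f(S\cap\Gamma_i)$ for a common monotone submodular function $f$ and given sets $\Gamma_i$. The best previous ratio was $O(\log\log n)$, due to Bamas, Garg and Rohwedder [3].

**Theorem 2.** The restricted submodular case has an $O(1)$-approximation in expected polynomial time.

Our constants are large and have not been optimized. A constant ratio for the general problem remains open, as does a polylogarithmic ratio in polynomial time.

**Overview.** Match most players to single big items. An unmatched player can collect many small items instead. Each of these starts a chain of displacements, which may force another player to collect small items. This produces trees whose branches are alternating paths. As in [7, 10, 18], logarithmically many levels suffice, but the paths may be long. Controlling their intersections is the obstacle identified in [5].

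Section 3 uses recursive greedy to find trees in which only branches of equal level and equal weight have to be disjoint. Section 4 gives the two main tools. One cuts a path once it has met many other paths, onto which its flow can then be spread. The other turns a bound on average conflict into a guarantee for every player. Section 5 rounds trees of height $H$ with loss $O(H^3)$. Section 6 reduces the height to $H=O(\log\log n)$.

We use several known ideas: the clustering of Bansal and Sviridenko [6], recursive greedy [11], path rerouting as in [10], and the combination of top-down thinning with bottom-up pruning from [5]. Lemma 9 adapts the fixed-point approach to stable matchings [15]. Lemma 10 uses resampling in the spirit of [17].

## 2. Setting

Assume $\mathrm{OPT}>0$. Then $f_i(\{j\})\le \mathrm{OPT}\le nf_i(\{j\})$ for some $i,j$. By trying polynomially many scalings and keeping the best result, we may assume that $16\le\mathrm{OPT}<32$. Fix a power of two $\delta\in[32/\alpha,64/\alpha)$. It suffices to give every player value $\delta$. We may assume $\delta\le2^{-70}$.

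Item $j$ is *big* for $i$ if $f_i(\{j\})\ge\delta$, and *small* otherwise. Let $\mathcal P_i$ be the polymatroid of vectors $x\ge0$ that are supported on the items small for $i$ and satisfy $x(S)\le f_i(S)$ for all $S$. We use three standard facts [16]:

- Membership in $\mathcal P_i$ can be tested in polynomial time.
- The vector of marginal values along an ordered set of small items lies in $\mathcal P_i$.
- All maximal vectors of $\mathcal P_i$ below a given vector have the same sum.

Let $V$ be the set of powers of two in $[1/n,\delta]$. A *bundle* for $i$ is a multiset of pairs $(j,v)$ with $v\in V$ whose vector $\sum v\mathbf 1_j$ lies in $\mathcal P_i$. Its *value* is $\sum v$. If $q\ge\delta$ is a power of two, a bundle of value at least $q$ has a sub-bundle of value exactly $q$: take its elements in decreasing order. Every $q$ used below is a power of two and is at least $2^{-70}$.

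### 2.1 Flows and trees

Let $N$ be a matching of players to big items. A matched item has an *owner*, and all other items are *free*. The digraph $G$ on the items has an arc $j\to j'$, for $j'\ne j$, when $j'$ is big for the owner of $j$.

The algorithm gradually declares players *open* and gives each of them a bundle. If a player is opened more than once, one of its bundles is kept. A *sink* is an item that is free or has an open owner.

A *unit flow from $j$* is a probability distribution on walks in $G$ starting at $j$. The *congestion* of a family of flows is the maximum, over all items, of the total expected number of visits. A bundle is *served* if each of its elements $(j,v)$ has a unit flow from $j$ whose walks all end at sinks.

A *tree* is a rooted structure in which each node is labelled by a player and carries a bundle for that player. Each element $(j,v)$ of this bundle is a *branch* of value $v$, and comes with a path in $G$ starting at $j$. The path may be a single item. A branch either is a *leaf* or has a child node, labelled by the owner of the last item of its path. We identify a branch with its path when convenient. Distinct branches remain distinct even if their paths coincide.

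- The root's branches have *level* 1, their children's branches have level 2, and so on. The *height* is the largest level. The *depth* of a node is the number of branches above it.
- The *weight* $w(e)$ of a branch $e$ is the product of the values of the branches from the root to $e$, including $e$.
- A *$q$-tree* is a tree in which every bundle has value exactly $q$.
- A tree is *closed* if all its leaves end at sinks.
- A tree is *separated* if distinct branches of the same level and weight are vertex-disjoint.
- A family of branches has *load* at most $C$ if every item lies on at most $C$ of them.

A *subtree* is obtained by deleting some branches together with everything below them. Separation is preserved by taking subtrees, by truncating at a level, and by passing to the part below a node.

To *thin a $q$-tree by $k$ on $t$ levels*, where $k$ is a power of two, split every bundle into $k$ numbered parts of equal value. For each $(r_1,\dots,r_t)\in[k]^t$, keep part $r_d$ at each level $d\le t$ and part 1 at deeper levels. This gives $k^t$ subtrees, each a $(q/k)$-tree. A branch of level $d\le t$ lies in a $k^{-d}$ fraction of them. A deeper branch lies in at most one.

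The *price* of a level-$d$ branch of a $q$-tree is $\omega(e)=(2/q)^dw(e)$. The total price of level $d$ is at most $2^d$.

**Lemma 3 (pruning).** Mark branches of total price less than 1 as deleted. Working upwards, say that a branch *survives* if it is not deleted and its child, if any, survives. A node survives if its surviving branches have total value at least $q/2$. Then the root survives.

*Proof.* We show by induction that a node that does not survive has deleted price at least 1 below it, with prices computed from that node. Each of its non-surviving branches of value $v$ accounts for deleted price at least $2v/q$, either directly or by induction. These branches have total value more than $q/2$. ∎

### 2.2 Clustering

**Lemma 4 (after [6]).** Let $z$ be a fractional matching in a bipartite graph. For a left vertex $u$, let $y_u=1-\sum_wz_{uw}$ be its deficiency. In polynomial time one can find vertex-disjoint connected acyclic subgraphs, called *clusters*, such that:

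1. every right vertex of a cluster has degree two in it;
2. every cluster has total deficiency at least $1/2$;
3. the left vertices outside the clusters can be matched to right vertices outside them.

Consequently, for any choice of one left vertex in each cluster, all other left vertices can be matched.

*Proof.* Cancel cycles, preserving fractional degrees, until the support of $z$ is a forest. Ignore isolated right vertices and root each component at a left vertex. At each right vertex, delete all child edges except a heaviest one. Each deleted edge has $z$-value at most $1/2$.

In the resulting pieces, right vertices have degree at most two. If a piece has a right vertex of degree one, re-root it there and match each left vertex to its parent. Every other piece is a cluster. It has $k$ left and $k-1$ right vertices, for some $k$, and at most one deleted edge touches its left vertices. Its deficiency is therefore at least $k-(k-1)-1/2$.

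For the last claim, root each cluster at the chosen vertex and match the other left vertices to their parents. ∎

**Lemma 5 (regrouping).** Consider unit flows of congestion at most an integer $K$, and a set of *candidates*, each located at an item. Suppose every walk either ends at a sink or is assigned to a candidate located at its last item. Suppose candidate $u$ is assigned total flow $y_u\le1$.

Then one can find disjoint groups of candidates, each of $y$-mass at least $1/2$, with the following property. For any choice of one candidate per group, the flows can be replaced by unit flows with the same starting items and congestion at most $K$, ending at sinks or at the items of chosen candidates.

*Proof.* We build a bipartite graph. The left side has a vertex for each flow, $K$ copies of each item, and a vertex for each candidate. The right side has a twin of each item copy, a twin of each candidate, and $K$ terminals for each sink. The edges are as follows.

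- Each item copy and each candidate is joined to its twin.
- A flow is joined to the twins of the copies of its starting item.
- A copy of $j$ is joined to the twins of the copies of its out-neighbours, the twins of the candidates at $j$, and any terminals of $j$.

Spread the flows evenly over the copies. Then use the edges of the first kind to fill every twin to degree one. In this fractional matching, candidate $u$ has deficiency $y_u$ and every other left vertex has deficiency zero. Apply Lemma 4, and let the candidates in each cluster form a group.

Given a choice of candidates, match all other left vertices. From each flow vertex, repeatedly follow the matching edge and pass from the twin reached to its original. These walks are disjoint, and each ends at a terminal or a chosen candidate. They give the required flows. ∎

### 2.3 The base matching

Let $z$ be a fractional matching of players to big items, with deficiencies $y$. Apply Lemma 4 and view each cluster as an acyclic graph on players whose edges are items. Root it at a weighted centroid $r$, so that every component left by deleting $r$ has at most half of the cluster's $y$-mass. Let $N=N(z)$ be the matching of Lemma 4 that misses exactly the centroids.

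We give each cluster two *sides*, which are sets of players. If $r$ has at least a quarter of the mass, both sides are $\{r\}$. Otherwise, $\{r\}$ and the components each have at most half of the mass. We can then partition them into two sides, each with at least a quarter. In both cases every side has $y$-mass at least $1/8$.

**Lemma 6.** Suppose every side contains an open player, every open player has a bundle of value at least $\beta$, and these bundles are served with congestion at most $K$. If $\delta\le\beta/(4K)$, then an allocation of value at least $\delta$ can be found in polynomial time.

*Proof.* For $a=1,2$, re-root every cluster at an open player on its $a$-th side, obtaining a matching $N_a$. Both matchings cover all non-open players and use the same items as $N$. The two re-rooting paths in a cluster share no item. Hence the average of $N_1$ and $N_2$ gives every edge of $N$ weight at least $1/2$.

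Scale the flows by $1/(2K)$ and apply them to this average. For a walk $j_1,\dots,j_t$ of scaled amount $\varepsilon$ serving player $i$, give $\varepsilon$ of $j_1$ to $i$. The owner of $j_a$, if any, gives up $\varepsilon$ of $j_a$ and, if $a<t$, receives $\varepsilon$ of $j_{a+1}$.

No owner gives up more than $1/2$, and no item is over-assigned. Each non-open player still holds a total of one unit of big items. Each open player holds small items of fractional value at least $\beta/(2K)\ge2\delta$, measured by the vector $x$ of its bundle. Discard the big items held by open players.

Now round as in [19]. Cut each player's holdings into slots of size one, in decreasing order of $x_j$ for open players, and discard the last slot if it is incomplete. The slots are fractionally matched to items, so an integral matching covers them all. A non-open player receives a big item. For an open player, the item in each slot is worth at least the fractional value of the next slot. This player therefore loses at most $\max_jx_j\le\delta$, and receives a set $S$ with $f_i(S)\ge x(S)\ge\delta$. ∎

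## 3. A forest of polylogarithmic load

Put $\ell=1+\lfloor\log n/\log(1/\delta)\rfloor$. In this section no player is open, so the sinks are the free items.

**Proposition 7.** In expected time $n^{O(\ell)}$ one can find a base matching $N(z)$, an integer $L=O(\log^4n)$, and for every side a group of $L$ closed separated $\frac1{16}$-trees whose root labels lie in that side. The forest $F$ of all these trees has load at most $100L$.

### 3.1 Growing a cheap tree

Fix an optimal allocation, and call a player *light* if it receives no big item in it. Given item costs $c(j)\ge0$, let $c(T)$ be the sum, over all branches of a tree $T$, of the costs of the items on the branch.

**Lemma 8.** Given any $N$, $c$ and player $i$, an $n^{O(\ell)}$-time algorithm either fails or returns a closed separated $\frac1{16}$-tree $T_i$ of height at most $\ell$ with root label $i$. It succeeds for every light player, and
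$$\sum_{i\text{ light}}c(T_i)\le\sum_jc(j).$$

*Proof.* A *class* is a pair consisting of a level and a weight. Each class has its own unit-capacity network. It has an arc $j^-\to j^+$ of cost $c(j)$ for every item, and an arc $j^+\to j'^-$ of cost zero for every arc $j\to j'$ of $G$. A *state* consists of a 0/1 flow in every class, initially zero. In residual networks, a reversed arc has the same nonnegative cost as the original.

**The algorithm.** The procedure $\mathrm{Grow}(i,d,w)$ builds a node labelled $i$ at depth $d$, below a branch of weight $w$. It fails if $d=\ell$. Otherwise it starts with the empty bundle. While the bundle has value less than $1/16$, it considers all *trials* of the following form.

1. Choose a pair $(j,v)$ whose addition still gives a bundle for $i$, and choose an item $j'$.
2. In class $(d+1,wv)$, augment along a cheapest residual path from $j^-$ to $j'^+$.
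3. If $j'$ has an owner $i'$, call $\mathrm{Grow}(i',d+1,wv)$.

A trial fails if the path does not exist or the call fails. Its cost is the total cost of the augmentations it keeps, including recursive ones. All trials start from the current state. The procedure keeps a successful trial that minimizes cost divided by $v$, and fails if there is none.

Every completed bundle has value at most $1/16+\delta\le1/8$. The top call $\mathrm{Grow}(i,0,1)$ takes time $n^{O(\ell)}$.

When the top call returns, decompose the flow of each class into paths, discarding cycles. These paths are vertex-disjoint in $G$. They may pair the starts and ends of the class differently from the trials. Keep each child with its end, and attach it to the branch whose path now reaches that end. This preserves levels and weights. Trimming bundles to value $1/16$ gives a closed separated tree whose cost is at most the cost of the call.

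**Plans.** A *plan* for a call is a tree-like structure with root label $i$ and height at most $\ell-d$. Every node has a bundle of value 1, on distinct items, such that twice its vector lies in the polymatroid of the node's player. A branch starting at $j$ is of one of two kinds.

- It is a *hole*, with no path and no child.
- It has a residual path in its class from $j^-$ to some $j'^+$. If $j'$ is not free, the branch has a child labelled by the owner of $j'$.

Paths in the same class must be arc-disjoint. With level $k(e)$ and weight $w(e)$ measured from the plan's root, branch $e$ belongs to class $(d+k(e),w\cdot w(e))$. Define
$$h=\sum_{\text{holes }e}4^{k(e)}w(e),\qquad g=\sum_{\text{non-holes }e}2^{-k(e)}\operatorname{cost}(e).$$

*Claim. If a call has a plan with $h\le1$ in its initial state, then it succeeds with cost at most $g$.*

We use induction on $\ell-d$. It suffices to show that every iteration has a trial with cost-to-value ratio at most $8g$. Suppose the earlier iterations did. They have produced a bundle with vector $x$ and value $\sigma<1/16$, at cost at most $8g\sigma\le g/2$.

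We first adapt the initial plan to the current state. Fix a class. Let $\phi'$ be its current flow, reached by $t$ augmentations since the call began. Let $\phi^*$ be its flow at the start of the call, augmented along all the plan's paths. Then $\phi^*-\phi'$ is a 0/1 flow in the current residual network. Its supplies are the plan's starts and the $t$ new ends. Its demands are the plan's ends and the $t$ new starts.

Flow decomposition therefore joins all but at most $t$ of the plan's starts to distinct ends of the plan, by arc-disjoint residual paths. These paths cost at most the old paths plus the $t$ augmentations. Re-attach children as above, make the lost starts into holes, and discard everything disconnected from the root.

The augmentations at relative level $k$ have total relative weight at most $8^{-k}$. So the adapted plan satisfies
$$h'\le1+\sum_{k\ge1}4^k8^{-k}=2,\qquad g'\le g+\tfrac12\cdot\tfrac g2=\tfrac54g.$$

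Consider a root branch $e$ of this plan, of value $v_e$. If it is a hole, put $h_e=1$ and $g_e=0$. Otherwise let $h_e$ be the $h$-value of its child's plan, and let $g_e$ be its own cost plus the $g$-value of that plan. A missing child contributes zero. Then
$$\sum_ev_eh_e=h'/4\le\tfrac12,\qquad\sum_eg_e=2g'\le\tfrac52g.$$
In particular, the root branches with $h_e<1$ have total value at least $1/2$.

Let $x^*$ be the vector of the plan's root bundle. Extend $x$ to a maximal vector $x+u\in\mathcal P_i$ with $0\le u\le2x^*$. Since $2x^*\in\mathcal P_i$, the sum of $x+u$ is at least 2. Thus $\sum_j(2x_j^*-u_j)\le\sigma$. A root branch at $j$ can be added to the current bundle unless $u_j<x_j^*$. The branches with $u_j<x_j^*$ have total value at most $\sigma$.

Hence the addable root branches with $h_e<1$ have total value at least $7/16$. One of them satisfies $g_e/v_e\le\frac52\cdot\frac{16}7g\le8g$. Augmenting at its level does not affect its child's plan. By induction, the corresponding trial succeeds with cost at most $g_e$. This proves the claim.

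**Plans from the optimum.** For each light player, take the marginal values along its optimal set. Halve them, round them down to powers of two, and discard those below $1/n$. This leaves a bundle of value at least 3, and twice its vector lies in the polymatroid.

For each non-light player, fix one big item in its optimal set. From each element of the light bundles, follow the map that sends an item to the fixed item of its owner. Stop at a free item or at an item with a light owner. The map is injective and its image avoids the light bundles. All these paths are therefore finite and vertex-disjoint.

Draw an arc from light player $i$ to light player $i'$ when a path of $i$ ends at the item owned by $i'$. In-degrees are at most one, so the cycles are disjoint. Delete one branch from each cycle, leaving a forest.

At each node, delete the $1/\delta$ branches whose children have the most descendants, or all branches with children if there are fewer. A remaining child had at most a $\delta$ fraction of its parent's descendants, so the height is now at most $\ell$. Every bundle retains value at least $3-\delta-1\ge1$. Trim it to value 1.

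The part below each light player is a plan without holes for the zero state. For each $k$, an item lies at level $k$ in at most one of these plans. Their $g$-values therefore sum to at most $\sum_jc(j)$, and the claim completes the proof. ∎

### 3.2 Proof of Proposition 7

A separated tree of height at most $\ell$ has load at most the number of classes, which is some $\Delta=O(\log^3n)$. The optimum gives a matching $z^*$ whose deficiency vector $y^*$ is the indicator of the light players.

Run the ellipsoid method [16] over the fractional matchings $z$. At a queried matching with deficiencies $y$, build $N(z)$. For a probability vector $c$ on the items, apply Lemma 8 to every player with $y_i>0$. There are three outcomes.

1. The call for some $i$ fails. Then the inequality $y'_i\le0$ separates $y$ from $y^*$.
2. We have $\sum_iy_ic(T_i)>2$. Then the inequality $\sum_{i:y_i>0}y_i'c(T_i)\le1$ separates $y$ from $y^*$. It still does after its coefficients are rounded down to multiples of $1/n$.
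3. The vector of $y$-weighted item loads, whose entries lie in $[0,n\Delta]$, has $c$-average at most 2.

Choose successive vectors $c$ by multiplicative weights [1]. If outcome 3 occurs for polynomially many rounds, the mean of the load vectors is at most 3 in every coordinate, and we accept $z$. Otherwise we pass the separating inequality to the ellipsoid method. These inequalities have polynomial encoding length and all hold at $z^*$. So some $z$ is accepted after polynomially many queries.

We now have, for each $i$ with $y_i>0$, a distribution on trees with root label $i$. The $y$-weighted expected load of every item is at most 3. For each side, draw $L$ trees independently, each by choosing a player of the side with probability proportional to $y_i$ and then a tree from its distribution.

Every side has mass at least $1/8$, and every player lies in at most two sides. So each item has expected load at most $48L$. For a suitable $L=O(\Delta\log n)$, Chernoff's bound gives load at most $100L$ with probability at least $1/2$. Repeat until this holds. ∎

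## 4. Two tools

### 4.1 Cutting paths

**Lemma 9 (stems).** Let a finite family of paths be partitioned into *units*, and let $M\ge1$ be an integer. In polynomial time one can give each path $P$ a possibly empty prefix, its *stem*, and a set $\Lambda(P)$ of at most $M$ paths from other units, its *lines*. Calling $P$ a *user* of its lines, the following hold.

- **(a)** Either the stem is all of $P$, and we call $P$ *whole*, or $P$ has $M$ lines, each containing a vertex of the stem or the first vertex of $P$ after the stem. In the second case we call $P$ *cut*.
- **(b)** Every path has at most $M$ users, and they lie in distinct units.
- **(c)** If the stems of $P\in s$ and $Q\in s'$ meet, for distinct units $s,s'$, then $\Lambda(P)\cap s'\ne\emptyset$ or $\Lambda(Q)\cap s\ne\emptyset$.

*Proof.* A *contact of $P$* is a triple $e=(P,Q,v)$, where $Q$ is in another unit and $v\in P\cap Q$. It *involves* the unit of $Q$. Write $\bar e=(Q,P,v)$. Order the contacts of $P$ by the position of $v$ on $P$, breaking ties arbitrarily.

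For a set $X$ of contacts, call $e=(P,Q,v)$ *$X$-blocked* if the contacts of $P$ in $X$ that precede $e$ involve the unit of $Q$, or involve at least $M$ units. Put
$$\Phi(X)=\{e:\bar e\text{ is not }X\text{-blocked}\}.$$
The map $\Phi$ reverses inclusion, so $\Phi^2$ preserves it. Iterating $\Phi^2$ from $\emptyset$ gives an increasing sequence of sets, each satisfying $X\subseteq\Phi(X)$. Its limit $X$ and the set $Y=\Phi(X)$ satisfy
$$X=\Phi(Y)\subseteq Y.$$

Let $\Lambda(P)$ consist of those $Q$ for which some $(P,Q,v)\in Y$ is not $Y$-blocked. These contacts are the first $Y$-contacts of $P$ with each of the first $M$ units involved, or with all of them if there are fewer. If there are $M$, end the stem just before the vertex of the last one. Otherwise leave $P$ whole. This gives (a).

If $e\in Y$ is not $Y$-blocked, then $\bar e\in\Phi(Y)=X$. Also $\bar e$ is not $X$-blocked, because $e\in\Phi(X)$. A path has at most $M$ contacts in $X$ that are not $X$-blocked, and they involve distinct units. This gives (b).

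For (c), let $v$ lie in both stems and put $e=(P,Q,v)$. The $Y$-contacts of $P$ at vertices up to and including $v$ involve fewer than $M$ units, each of which contains a line of $P$. So if $\Lambda(P)\cap s'=\emptyset$, then $e\notin Y$ and $e$ is not $Y$-blocked. If also $\Lambda(Q)\cap s=\emptyset$, the same argument shows that $\bar e$ is not $Y$-blocked. Then $e\in\Phi(Y)\subseteq Y$, a contradiction. ∎

### 4.2 Selecting an option from every group

**Lemma 10 (ordering).** Consider disjoint groups of $m$ *options* each, and numbers $d(o,o')\ge0$ for options in different groups. Suppose that $\frac1m\sum_{o'}d(o,o')\le\varepsilon$ for every $o$. In expected polynomial time one can select one option per group and order the selected options so that each selected $o$ satisfies
$$\sum_{o'\text{ before }o}d(o,o')\le4\varepsilon.$$

*Proof.* Maintain a list, initially empty. In each step, the first group with no option in the list draws a uniformly random option and puts it at the front. Drawing $o'$ adds damage $d(o,o')$ to every other listed option $o$. An option is removed when the damage it has received since it was drawn exceeds $4\varepsilon$. If the process stops, the list is as required.

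We claim that, from *any* state, each group draws at most twice in expectation during the next $t$ steps. We use induction on $t$, the case $t=0$ being trivial. Condition on the history up to the group's first draw $o$, if there is one. At most $t-1$ steps remain, in which every other group draws at most twice in expectation. Each draw is uniform given the past, so the expected damage to $o$ is at most $2\varepsilon$.

By Markov's inequality, $o$ is removed with probability at most $1/2$. If it is removed, its group draws at most twice more in expectation, again by induction. The total is at most $1+\frac12\cdot2=2$, which proves the claim. The expected number of steps is thus at most twice the number of groups. ∎

In our applications the options are separated $q$-trees of height at most $H$. Branches of different options are regarded as distinct, and we may restrict attention to a given set of levels. Fix an integer $J\ge1$.

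The *type* of a branch is the pair consisting of its level and $\log w(e)\bmod J$. There are at most $HJ$ types. A *unit* consists of all branches of one option with a given level and weight. The branches of a unit $s$ are vertex-disjoint and have a common price $\omega(s)$. **We only ever compare units of the same type**, and we apply Lemma 9 to each type separately.

**Lemma 11 (selection).** Suppose each group has $m$ options. Let numbers $a(s,s')\ge0$, for distinct units of the same type, satisfy
$$a(s,s')\le\lambda|s'|,\qquad\sum_{s'}a(s,s')\le\rho_d|s|\quad\text{when }s\text{ has level }d.$$
Then one can select one option per group and order the selected units so that, with $b(s)=\sum_{s'\text{ before }s}a(s,s')$, every selected option $o$ satisfies
$$\sum_{s\text{ in }o}\omega(s)b(s)\le\frac4m\sum_{d=1}^H2^d\rho_d+2^{H+2-J}\lambda.$$

*Proof.* Put $d(o,o')=\sum_{s\text{ in }o,\ s'\text{ in }o'}\omega(s)a(s,s')$. Level $d$ of an option has total price at most $2^d$, so Lemma 10 applies with $\varepsilon=\frac1m\sum_d2^d\rho_d$. Order the units by their options, and within an option by decreasing weight. The other options contribute at most the first term.

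Within one option, distinct units of the same type have prices differing by a power of $2^J$. A unit $s'$ therefore contributes at most $\lambda|s'|\cdot2^{1-J}\omega(s')$ to the lighter units of its option. Since $\sum_{s'}|s'|\omega(s')\le2^{H+1}$, this gives the second term. ∎

After a selection, a line of a branch in a selected unit $s$ is *valid* for that branch if it has no user in a selected unit before $s$. The line itself need not belong to a selected option.

## 5. Rounding trees of bounded height

**Proposition 12.** Consider groups of $L$ closed separated $q$-trees each, all of height at most $H$. Suppose that, for every $d$, their level-$d$ branches together have load at most $100L$.

In expected time $\operatorname{poly}(n,L,2^H)$ one can open a set of players that includes a root label from every group, give them bundles of value at least $2^{-13}q$, and serve these bundles with congestion $O(H^3)$.

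*Proof.* Thin every tree by $2^{12}$ on $H$ levels. Each group now has $m=2^{12H}L$ options, which are closed separated $(2^{-12}q)$-trees, and
$$\text{for every }d\text{, the level-}d\text{ branches have load at most }100m\,2^{-12d}.\tag{1}$$
We describe a round that opens a root label from each group and creates new groups of smaller height that again satisfy (1).

**Selection.** Put $J=H+5$ and $M_d=m/(64\cdot4^d)$, an integer that is at least 4. Apply Lemma 9 with $M=M_d$ to each type of level $d$.

Let $\nu(s,s')$ be the size of a maximum matching between the branches of $s$ and those of $s'$, where two branches are adjacent if their stems meet. Let $\sigma(s,s')$ be the number of lines with a user in each of $s$ and $s'$. Put
$$a(s,s')=\nu(s,s')+\sigma(s,s')/M_d.$$
Clearly $a(s,s')\le2|s'|$. By Lemma 9(c),
$$\nu(s,s')\le|\{P\in s:\Lambda(P)\cap s'\ne\emptyset\}|+|\{Q\in s':\Lambda(Q)\cap s\ne\emptyset\}|.$$
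Every branch has at most $M_d$ lines and at most $M_d$ users. Hence $\sum_{s'}\nu(s,s')\le2M_d|s|$ and $\sum_{s'}\sigma(s,s')\le M_d^2|s|$.

Apply Lemma 11 with $\lambda=2$ and $\rho_d=3M_d$. Every selected option satisfies
$$\sum_s\omega(s)b(s)\le\tfrac3{16}+\tfrac14<\tfrac12.\tag{2}$$

**Routing.** Delete every selected cut branch with fewer than $M_d/2$ valid lines. In unit $s$, this deletes at most $2\sum_{s'\text{ before }s}\sigma(s,s')/M_d$ branches.

Now process the levels from the bottom up, determining survival as in Lemma 3. Fix a type at the current level $d$. Call a selected branch of this type *active* if it is not deleted and its child, if any, survives. Build the following network.

- Every item has capacity 1.
- Each active branch $P$ has a private source of supply 1, followed by the items of its stem, joined by arcs of infinite capacity.
- If $P$ is whole, it has an exit of capacity 1 at its last item.
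- If $P$ is cut, it has an exit of capacity $2/M_d$ for each valid line. Take a vertex $v$ where that line meets $P$ as in Lemma 9(a). The exit leaves from the predecessor of $v$ on $P$, or from the private source if $v$ is the first item.
- The sources of unit $s$ share an *overflow* exit of capacity $r(s)=\sum_{s'\text{ before }s}\nu(s,s')$.

We claim that all supply can reach the exits. Consider a finite cut. If it does not contain the overflow exit of $s$, it contains all the supplies of $s$. Otherwise, for each active $P\in s$, it contains the supply of $P$, or all the private exits of $P$, or some item $z(P)$ on the stem of $P$. In the first two cases, capacity at least 1 is charged to $P$ alone.

Charge each item $z(P)$ to the branch in the earliest unit that chose it. Within a unit, the items $z(P)$ are distinct. So the pairs $P\in s$, $Q\in s'$ with $z(P)=z(Q)$ form a matching, of size at most $\nu(s,s')$. At most $r(s)$ branches of $s$ are therefore left without a charge, and the overflow exit pays for them. The claim follows from the max-flow min-cut theorem.

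Delete the branches that send more than half of their supply to the overflow exit. There are at most $2r(s)$ of them in unit $s$. Rescale the non-overflow part of each remaining branch's flow to a unit flow. Flow that leaves by the exit for a line moves to $v$ and follows that line to its end.

In total, unit $s$ loses at most $2b(s)$ branches to deletion. By (2) and Lemma 3, every selected root survives. Open the labels of all surviving nodes, with their surviving branches as bundles. These have value at least $2^{-13}q$.

Each type contributes congestion at most 2 along stems. A level-$d$ line is valid for at most one selected branch, so it carries at most $4/M_d=2^84^d/m$. By (1), the total congestion is at most
$$2HJ+100\sum_{d\ge1}2^84^d2^{-12d}\le2HJ+100.$$

**The next round.** Flow that leaves at the end of an active whole branch has reached a sink. So has flow that follows a line which is a leaf. All other flow follows a line with a child node $u$, and we assign it to $u$ as a candidate.

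Apply Lemma 5. A candidate of depth $d$ has mass at most $2^84^d/m$. Replace it by $2^94^d$ copies of the tree below it. Each new group has mass at least $1/2$, so it receives at least $m$ trees. Keep exactly $m$ of them.

These trees are closed and separated, and their maximum height has decreased. By (1), their level-$k$ load is at most
$$\sum_{d\ge1}2^94^d\cdot100m\,2^{-12(d+k)}\le100m\,2^{-12k}.$$
Thus (1) holds again. This also bounds the size of every round.

The next round opens a root label in each new group. Lemma 5 then serves the bundles of the present round with congestion at most $2HJ+100$. A round of height one creates no candidates. So there are at most $H$ rounds, and the total congestion is at most $H(2HJ+100)=O(H^3)$. ∎

## 6. Reducing the height

Let $F$ and $L$ be as in Proposition 7. Take the least integer $D\ge2$ such that
$$H=4D,\qquad M=4^H\qquad\text{satisfy}\qquad M\ge800HL.$$
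Then $H=O(\log\log n)$.

Thinning on $D$ levels leaves a large amount of slack below those levels. We use it to make stems disjoint, so that branches can later be removed without affecting the flows of other branches.

**Lemma 13.** Let $\mathcal T$ be a family of separated $q$-trees, not necessarily closed, of height at most $H$ and total load at most $C$. In expected polynomial time one can find a $(2^{-33}q)$-subtree of each tree, and a unit flow from the first item of every branch of level greater than $D$ in these subtrees, such that:

1. Each flow either follows its own branch or *leaks*. Every walk of a leaking flow is assigned to a branch of $\mathcal T$ and ends at that branch's last item.
2. Every branch of $\mathcal T$ is assigned flow at most $4/M$.
3. The congestion is at most $4H^2+4C/M$.

*Proof.* Thin each tree by $2^{32}$ on $D$ levels. This makes it a group of $m=2^{32D}=M^4$ options. We consider only branches of level greater than $D$, each of which lies in at most one option. Put $J=4H$, so that $2^J=M^2$. Apply Lemma 9 with parameter $M$ to each type. Throughout, $\Lambda$ denotes the lines given by that lemma.

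**A second cut.** For each unit $s$, consider the branches $Q$ with $\Lambda(Q)\cap s\ne\emptyset$. There are at most $M|s|$ of them. One at a time, each such $Q$ scans its original stem from the start. On reaching an item that lies on some $P\in s$, it *claims* $P$, unless

- $P$ has already been claimed by a branch in the unit of $Q$, or
- $P$ has already been claimed $M^3$ times.

A branch claimed $M^3$ times is called *full*. If $Q$ makes $M$ claims in $s$, it stops scanning. It then obtains an alternative stem, ending just before the current item, with the $M$ claimed branches as lines.

After all scans, every branch adopts its shortest stem, original or alternative, with the corresponding lines. Property (a) of Lemma 9 still holds. Every branch now has at most $M+M^3$ users, with at most two in any unit. The branches of $s$ receive at most $M^2|s|$ claims, so at most $|s|/M$ of them are full.

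Let $W(s,s')$ be the set of $P\in s$ such that $\Lambda(P)\cap s'\ne\emptyset$ or $P$ was claimed by a branch of $s'$. Then
$$|W(s,s')|\le(1+M)|s'|,\qquad\sum_{s'}|W(s,s')|\le(M+M^2)|s|.$$
Moreover:
$$\text{if the final stems of }P\in s\text{ and }Q\in s'\text{ meet, then }P\text{ is full or }P\in W(s,s').\tag{3}$$
Indeed, if $\Lambda(P)\cap s'=\emptyset$, then Lemma 9(c) shows that $Q$ performed a scan for $s$. That scan reached the common item, since the item is on the final stem of $Q$. At that moment $P$ was full, or already claimed by $s'$, or became claimed by $Q$.

**Selection.** Let $\sigma(s,s')$ count the pairs $(P,R)$ such that $P\in s$ and $R$ is a final line both of $P$ and of a branch in $s'$. Then
$$\sigma(s,s')\le2M|s'|,\qquad\sum_{s'}\sigma(s,s')\le M(M+M^3)|s|.$$
So $a(s,s')=|W(s,s')|+2\sigma(s,s')/M$ satisfies the hypotheses of Lemma 11 with $\lambda=2M$ and $\rho_d=3M^3$.

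Apply that lemma. In each selected unit $s$, delete the full branches, the branches in $W(s,s')$ for any earlier $s'$, and the cut branches with fewer than $M/2$ valid final lines. This deletes at most $|s|/M+b(s)$ branches. The deleted price in each selected option is at most
$$\frac{2^{H+1}}M+\frac{4\cdot2^{H+1}\cdot3M^3}{M^4}+\frac{2^{H+2}\cdot2M}{M^2}=34\cdot2^{-H}<1.$$
By Lemma 3 its root survives. Trimming the surviving part gives a $(2^{-33}q)$-subtree.

**Flows.** A remaining whole branch sends its flow along itself. A remaining cut branch divides its flow equally among its valid lines. Each share follows the branch until it meets the line, and then follows the line, to which it is assigned.

By (3), the remaining stems of each type are disjoint, and there are at most $4H^2$ types. A line is valid for at most two selected branches, each of which sends it at most $2/M$. All three assertions follow. ∎

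**Proposition 14.** In expected polynomial time one can:

1. open some players and give them bundles of value $2^{-70}$;
2. find, for every node $u$ of $F$, a closed separated $2^{-37}$-tree $A(u)$ of height at most $H$, which is a truncated subtree of the part of $F$ below $u$;
3. find disjoint groups of $L$ non-root nodes of $F$ each.

Once each of these groups contains a node with an open label, the bundles in part 1 can be served with congestion at most $8H^2+1$.

*Proof.* Call a node of $F$ *odd* if its depth is $D$ modulo $2D$, and *even* if its depth is $0$ modulo $2D$. We apply Lemma 13 twice. The first application routes the $D$ levels below odd nodes, and the second routes the $D$ levels below even nodes.

**First application.** For every node $u$, let $t(u)\in[D,3D)$ be the integer with
$$\operatorname{depth}(u)+t(u)\equiv D\pmod{2D}.$$
Take the first $t(u)+D$ levels below $u$. Apply Lemma 13 to the family of all these trees, obtaining $2^{-37}$-trees $S(u)$. Let $A(u)$ consist of the first $t(u)$ levels of $S(u)$.

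Call the nodes at depth $t(u)$ in $S(u)$ the *frontier* of $u$. They are odd, and every branch of $S(u)$ below them has received a flow. If $u$ is even, then $t(u)=D$.

**Second application.** For every $u$ and every $z$ in its frontier, form a tree $T(u,z)$ as follows. Start with the part of $S(u)$ below $z$. Whenever one of its level-$D$ branches has a child $u'$ in $F$, which is then even, attach $A(u')$ there.

The result is a $2^{-37}$-tree of height at most $2D$. It is separated, because it is a truncated subtree of the part of $F$ below $z$. Apply Lemma 13 to the family of all $T(u,z)$. Open the labels of all nodes in the resulting $2^{-70}$-trees, with the bundles of those nodes.

Every frontier node is the root of some $T(u,z)$, so its label is now open. Hence every $A(u)$ is closed.

Every branch in the new bundles has a flow. It comes from the first application if its level in $T(u,z)$ is at most $D$, and from the second otherwise. No flow is used twice.

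A flow that follows its own branch ends at a sink. Indeed, if the branch is a leaf of $F$, it ends at a free item. Otherwise its child in $F$ lies in the same output tree or in the frontier of some $u'$. In both cases the child's label is open.

**Leaks.** In the first family, a branch of $F$ occurs at most once for each of its nearest $H$ ancestor nodes. In the second, it determines $z$ and leaves at most $2D$ choices for $u$. So it has at most $H$ copies in each family, and each family has load at most $100HL$. The total congestion is at most
$$8H^2+800HL/M\le8H^2+1.$$

Each branch of $F$ is assigned total flow at most $8H/M\le1/(100L)$. If it is a leaf of $F$, this flow ends at a free item. Otherwise assign the flow to its child as a candidate.

Lemma 5 gives disjoint groups of non-root nodes. Each has mass at least $1/2$ and hence at least $L$ nodes. Keep $L$ nodes in each group. The last assertion of the proposition is the conclusion of Lemma 5. ∎

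## 7. Proofs of the theorems

**Proof of Theorem 1.** Compute $N$ and $F$ by Proposition 7, and apply Proposition 14. We now have two kinds of groups of $L$ nodes: the groups of roots of $F$, one for each side, and the groups from Proposition 14. All these groups are disjoint.

Replace each node $u$ in a group by $A(u)$. For each $d$, a branch of $F$ occurs at level $d$ in at most one tree $A(u)$. Each level therefore has load at most $100L$, and Proposition 12 applies.

It opens a root label in every group and serves its own bundles, of value at least $2^{-50}$, with congestion $O(H^3)$. Every side now contains an open player. The bundles from Proposition 14 can now be served as well.

The hypotheses of Lemma 6 thus hold with
$$\beta=2^{-70},\qquad K=O(H^3)=O((\log\log n)^3),$$
provided that $\delta\le\beta/(4K)$. The bound on $K$ does not depend on $\delta$, and $\delta<64/\alpha$. So this condition holds when $c$ is large enough. Every player receives value at least $\delta\ge\mathrm{OPT}/\alpha$.

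Proposition 7 takes expected time $n^{O(\ell)}=n^{O(\log n/\log\alpha)}$. All other steps take expected polynomial time. ∎

**Proof of Theorem 2.** Let $f_i(S)=f(S\cap\Gamma_i)$. An item $j$ that occurs in a bundle for $i$ satisfies $0<f_i(\{j\})<\delta$. Hence $f(\{j\})<\delta$, so $j$ is big for nobody and is free.

Every branch is therefore a single free item, and the procedure Grow never recurses. Proposition 7 runs in expected polynomial time and returns trees of height one. Apply Proposition 12 directly to $F$, with $H=1$. It gives constant $\beta$ and $K$, so Lemma 6 applies with a sufficiently small constant $\delta$. ∎
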